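\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newlist{parts}{enumerate}{1}
\setlist[parts]{label=(\alph*)}
\newlist{tfae}{enumerate}{1}
\setlist[tfae]{label=(\roman*)}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\pre}{\sqsubseteq}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The Borel monadic theory of the binary tree is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The monadic theory of $2^{\le\omega}$ with the prefix and lexicographic orders is undecidable when set quantifiers range over Borel sets. This refutes a conjecture of Shelah from 1975. Boolean combinations of $F_\sigma$ sets already suffice for undecidability. For the real line, the determinacy hypothesis in Manthe's theorem on decidability and elementary substructures can be replaced by a covering property that holds for all sets in Solovay's model, but it cannot be replaced by the Baire property.
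\end{abstract}

\section{Introduction}
Rabin \cite{Rab69} proved that S2S, the monadic second-order theory of the infinite binary tree, is decidable. A set of nodes can code a branch, or an $F_\sigma$ set of branches, so his theorem extends to quantifiers over such sets. Quantifiers over arbitrary sets of branches, or of reals, lead to undecidability \cite{She75,GS82}. Shelah conjectured that the Borel sets fall on the decidable side, both for the tree $2^{\le\omega}$ of finite and infinite binary sequences \cite[Conjecture 7A]{She75} and for $(\R,\le)$ \cite[Conjecture 7B]{She75}; see also \cite[p.~503]{Gur85} and \cite[2.22]{She00}. Manthe \cite{Man24} proved the second conjecture. He also showed that over $\R$ the Boolean combinations of $F_\sigma$ sets are an elementary substructure of the Borel sets. The first conjecture would strengthen the decidability theorems of both Rabin and Manthe. We show that it is false, and that neither half of Manthe's theorem extends to the tree.

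\begin{theorem}\label{borel}
The monadic theory of $2^{\le\omega}$ with the prefix and lexicographic orders and with quantification restricted to Borel sets is undecidable. So is the theory with quantification restricted to Boolean combinations of $F_\sigma$ sets. These two theories are different.
\end{theorem}

The closest earlier work is by Boja\'nczyk, Casares, Manthe and Parys \cite{BCMP26}. They derive Conjecture 7A from the conjecture that certain games on the tree, called Muller--Borel games, can be won with a finite memory whose size is computable from the number of states, and they verify special cases. By Theorem~\ref{borel}, their conjecture is false as well. They also report that D\v zamonja announced a proof of both of Shelah's conjectures in 2025, which they could not confirm. Theorem~\ref{borel} is incompatible with the announced result for the tree.

The new ingredient of our proof is that a quantifier over Borel sets can detect whether the branching of a subtree is bounded. The passage from boundedness to counting adapts the asymptotic mixes that Boja\'nczyk, Parys and Toru\'nczyk \cite{BPT16} introduced for the logic MSO+U. Boja\'nczyk, Kelmendi and Skrzypczak \cite{BKS19} used these on trees to express that a quantity is almost surely eventually constant, and we follow their plan with category in place of measure. The idea of interpreting a Cohen extension in a monadic theory is due to Gurevich and Shelah \cite{GS84}.

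For a class $\Gamma$ of subsets of $2^\omega$, the \textbf{$\Gamma$-theory} is the monadic theory of $2^{\le\omega}$ in which set variables range over all $A$ with $A\cap2^\omega\in\Gamma$. Call $X\subseteq2^\omega$ \textbf{continuously Baire} if $f^{-1}(X)$ has the Baire property for every continuous map $f$ from a Polish space to $2^\omega$. Borel sets are continuously Baire, so the undecidability statements in Theorem~\ref{borel} are instances of the next result.

\begin{theorem}[ZF+DC]\label{main}
Suppose that one of the following holds.
\begin{parts}
\item $\Gamma$ contains all Boolean combinations of $F_\sigma$ sets, and its members are continuously Baire.
\item $\Gamma$ contains all $\mathbf\Pi^0_3$ sets.
\end{parts}
Then there is a computable map $\phi\mapsto\phi^*$ such that a sentence $\phi$ of second-order arithmetic is forced by Cohen forcing if and only if $\phi^*$ belongs to the $\Gamma$-theory. In particular, true first-order arithmetic is many-one reducible to the $\Gamma$-theory.
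\end{theorem}

Section~\ref{secprelim} collects prerequisites. Section~\ref{secbound} defines boundedness and separates the two theories of Theorem~\ref{borel}. Section~\ref{secarith} completes the proof of Theorem~\ref{main}. Section~\ref{secline}, which is independent of the two preceding sections, proves the results on the real line stated in Section~\ref{secbaire}.

\subsection{Proof outline}
Consider a finitely branching tree, and number the children of each node from left to right. A threshold forbids an initial segment of the children at each node. Suppose that the branching is bounded, and let $X$ consist of the branches on which the least child number used infinitely often is even. Then every threshold that leaves enough room can be raised by at most one so that, above a suitable node, $X$ switches between being comeager and being meager among the permitted branches. The existence of a set with this behavior is a monadic statement.

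If the branching grows with the depth, no Borel set behaves in this way. Indeed, a Borel set has the Baire property in a finer topology, whose generic branches have child numbers tending to infinity. From this we construct a slowly growing threshold at which no switch occurs.

We can therefore express that finite sets attached to the nodes of a tree have locally bounded size. Asymptotic mixes then let us compare the sizes of such sets outside a nowhere dense set of nodes. This defines the locally constant functions from nodes to $\N$ together with their addition. These functions are the Cohen names for natural numbers.

\subsection{Consequences}
Rabin's theorem turns out to be optimal within the Borel hierarchy.

\begin{corollary}
Let $1\le\alpha<\omega_1$ and let $\Gamma$ be $\mathbf\Sigma^0_\alpha$, $\mathbf\Pi^0_\alpha$ or $\mathbf\Delta^0_\alpha$. The $\Gamma$-theory is decidable if and only if $\alpha\le2$.
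\end{corollary}
\begin{proof}
For $\alpha\ge3$ apply Theorem~\ref{main}(a). For $\alpha\le2$ the theory reduces to S2S by Fact~\ref{rabin}(a).
\end{proof}

By Theorem~\ref{main}(b), the unrestricted monadic theory of $2^{\le\omega}$ is undecidable in every model of ZF+DC. In contrast, that of $(\R,\le)$ is decidable under the axiom of determinacy \cite{Man24}. We can also bound the degree of the Borel theory from both sides.

\begin{corollary}
The Borel monadic theory of $2^{\le\omega}$ is many-one reducible to second-order arithmetic, and the second-order arithmetic of $L$ is many-one reducible to it. If $V=L$, it is many-one equivalent to second-order arithmetic.
\end{corollary}
\begin{proof}
For the upper bound, represent Borel sets by their codes. For the lower bound, relativize a sentence to the constructible reals, which have the same $\Sigma^1_2$ definition in a Cohen extension, and apply Theorem~\ref{main}.
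\end{proof}

We have not determined the exact degree in ZFC alone.

\subsection{The Baire property}\label{secbaire}
The general form of Manthe's theorem concerns \textbf{sufficiently stable} Boolean algebras of sets of reals. We will not need to unfold this closure condition \cite[Definition 1.3]{Man24}. It holds for the Boolean combinations of $F_\sigma$ sets, the Borel sets, the Boolean and the $\sigma$-combinations of analytic sets, the projective sets and the full power set. It also holds for the sets with the \textbf{restricted Baire property}, whose trace on every closed set $K$ has the Baire property in $K$ \cite[Sections 1.2 and 1.4]{Man24}.

Let $\mc B\subseteq\mc C$ be sufficiently stable. Assuming determinacy for the sets in $\mc C$, \cite[Theorem 1.2]{Man24} states that the monadic theory of $(\R,\le)$ restricted to $\mc B$ is decidable and that $\mc B$ is an elementary substructure of $\mc C$. It is conjectured in \cite[Conjecture 1.8]{Man24} that the Baire property suffices in place of determinacy. We show that a somewhat stronger regularity property suffices, and that the conjecture itself fails.

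Say that a family $\mc I$ of closed sets \textbf{$\sigma$-covers} a set if countably many members of $\mc I$ cover it. A set $A\subseteq\R$ has the \textbf{covering property} if every family of closed sets that $\sigma$-covers each $G_\delta$ subset of $A$ also $\sigma$-covers $A$.

\begin{theorem}[ZF+DC]\label{cover}
Let $\mc B\subseteq\mc C$ be sufficiently stable, and let every member of $\mc C$ have the covering property. Then the monadic theory of $(\R,\le)$ restricted to $\mc B$ is decidable, and $\mc B$ is an elementary substructure of $\mc C$.
\end{theorem}

This rests on the proof in \cite{Man24}, and not merely on the statement. It lowers the large cardinal hypothesis behind two corollaries of that paper to one inaccessible cardinal.

\begin{corollary}\label{solovay}
Let $L[G]$ arise from $L$ by the L\'evy collapse of an inaccessible cardinal to $\omega_1$. In $L(\R)^{L[G]}$, the unrestricted monadic theory of $(\R,\le)$ is decidable. In $L[G]$, the theory restricted to projective sets is decidable.
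\end{corollary}

\begin{theorem}[ZFC]\label{counter}
There is a monadic sentence about $(\R,\le)$ that is true for the Borel sets and false for the sets with the restricted Baire property. If $V=L$, it is also false for the Boolean combinations and for the $\sigma$-combinations of analytic sets.
\end{theorem}

Theorem~\ref{counter} refutes the elementarity part of the conjecture. We do not settle whether the Baire property implies decidability alone.

\section{Notation and prerequisites}\label{secprelim}
We have $0\in\N$, and $\#Y$ is the cardinality of $Y$. Elements of $2^{<\omega}$ are \textbf{nodes}, elements of $2^\omega$ are \textbf{branches}, and $\pre$ is the prefix order. We call $X$ meager or comeager \textbf{in} $K$ if $X\cap K$ is so in the subspace $K$. A \textbf{Cantor set} is a homeomorphic copy of $2^\omega$.

\subsection{Descriptive set theory}
Only the first of the following facts is needed for Theorems~\ref{borel} and~\ref{main}.

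\begin{fact}[{\cite[13.2, 13.3]{Kec95}}]\label{polish}
Declaring countably many closed subsets of a Polish space to be open generates a Polish topology.
\end{fact}

\begin{fact}[Kechris--Louveau--Woodin {\cite[21.22]{Kec95}}]\label{klw}
Let $A,B\subseteq\R$ be disjoint, with $A$ analytic. If every $F_\sigma$ superset of $A$ meets $B$, then there is a Cantor set $C\subseteq A\cup B$ such that $C\cap B$ is countable and dense in $C$.
\end{fact}

\begin{fact}[\cite{Sol94}]\label{solecki}
Analytic sets have the covering property.
\end{fact}

A set $P\subseteq2^\omega$ is \textbf{universally meager} if $f^{-1}(P)$ is meager whenever $f$ is a continuous map from a Polish space to $2^\omega$ that is constant on no nonempty open set. See \cite{Zak01,Zak08} for the equivalence with other definitions.

\begin{fact}[\cite{Grz84}]\label{grz}
Some universally meager subset of $2^\omega$ has the same cardinality as a nonmeager one.
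\end{fact}

\subsection{Logic}
\textbf{Definable} means definable without parameters in the $\Gamma$-theory. As $\emptyset\in\Gamma$, we can quantify over all sets of nodes, so every notion definable in S2S is definable. This includes finiteness of a set of nodes.

\begin{fact}[\cite{Rab69,Rab72}]\label{rabin}
\begin{parts}
\item S2S is decidable. It can quantify over branches, and over open and $G_\delta$ sets of branches. Here a set $D$ of nodes codes the open set of branches with a prefix in $D$, and the $G_\delta$ set of branches with infinitely many prefixes in $D$.
\item If an S2S formula is satisfied by some set of nodes, then it is satisfied by a regular language.
\end{parts}
\end{fact}

We formulate second-order arithmetic with the atomic formulas $a+b=c$ and $a\in Y$. This loses nothing. Indeed, $a$ divides $c$ if and only if $c$ lies in every set that contains $0$ and is closed under adding $a$. Multiplication is then defined through $a^2+a=\operatorname{lcm}(a,a+1)$ and $(a+b)^2=a^2+2ab+b^2$.

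\section{Defining boundedness}\label{secbound}
\subsection{Trees and thresholds}
\begin{definition}
A \textbf{tree} is a set $S$ of nodes with a $\pre$-least element such that each $v\in S$ has a finite nonzero number $d(v)$ of immediate successors in $(S,\pre)$. We call these the \textbf{children} of $v$ and number them $0,\dots,d(v)-1$ in lexicographic order. Passing to child number $n$ is a \textbf{step of size} $n$. The \textbf{depth} $|v|$ is the number of proper prefixes of $v$ in $S$. The tree is \textbf{bounded} if $d$ is bounded, and \textbf{widening} if $d(v)\ge|v|+2$ for all $v\in S$.
\end{definition}

Let $[S]$ be the compact set of branches with infinitely many prefixes in $S$. For $x\in[S]$, let $x|i$ be its prefix in $S$ of depth $i$, and let $x_i$ be the size of the step from $x|i$ to $x|(i+1)$.

\begin{definition}
A \textbf{threshold} is a function $t\colon S\to\N$ with $t<d$. For $u\in S$, let $S(t,u)$ consist of $u$ and all nodes that can be reached from $u$ when every step leaving a node $v$ must have size at least $t(v)$. This is again a tree, and we put $[t,u]=[S(t,u)]$. For a number $n$, we write $S(n,u)$ and $[n,u]$ when steps must have size at least $n$. Depths and sizes of steps always refer to $S$.
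\end{definition}

If $w\in S(t,u)$, then $[t,w]$ is a nonempty clopen subset of $[t,u]$, and these sets form a base of $[t,u]$. We code a threshold by the set containing child number $t(v)$ of each $v$. Being a tree, the tree $S(t,u)$, and pointwise relations such as $t+1<d$ and $t\le t'\le t+1$ are then definable.

Category is definable too. A set $X$ is comeager in $[S]$ if and only if there is $D\subseteq S$ such that every node of $S$ has an extension in $D$ and every branch with infinitely many prefixes in $D$ lies in $X$. Indeed, these branches form a dense $G_\delta$ subset of $[S]$. Conversely, suppose that $X\supseteq\bigcap_nO_n$ with the $O_n$ decreasing, open and dense in $[S]$. Enumerate $S$, and put into $D$ an extension of the $n$th node all of whose branches in $[S]$ lie in $O_n$. Exchanging $X$ with its complement in this formula defines meagerness.

\subsection{Alternating sets}
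\begin{definition}
A set $X\subseteq2^\omega$ \textbf{alternates} on a tree $S$ if for every threshold $t$ with $t+1<d$ there are a node $u\in S$ and a threshold $t'$ with $t\le t'\le t+1$ such that $X$ is comeager in one of $[t,u]$ and $[t',u]$ and meager in the other.
\end{definition}

By the preceding remarks, this is a definable property of $X$ and $S$.

\begin{lemma}\label{bounded}
On every bounded tree $S$, some Boolean combination of $F_\sigma$ sets alternates.
\end{lemma}
\begin{proof}
Let $X=\{x\in[S]\mid\liminf_ix_i\text{ is even}\}$. Each condition $\liminf_ix_i\ge j$ is $F_\sigma$, and only finitely many $j$ are relevant, so $X$ has the required form.

Let $t+1<d$. For $u\in S$, let $m(u)$ be the least value of $t$ on $S(t,u)$. Since $t$ is bounded, we can choose $u$ with $j=m(u)$ maximal. If $w\in S(t,u)$, then $S(t,w)\subseteq S(t,u)$, so $m(w)=j$. Thus all steps in $S(t,u)$ have size at least $j$, and a step of size $j$ is available above each of its nodes. Hence comeager many $x\in[t,u]$ have $\liminf_ix_i=j$.

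Let $t'=\max(t,j+1)$ on $S(t,u)$ and $t'=t$ elsewhere. Then $t\le t'\le t+1$, and all steps in $S(t',u)$ have size at least $j+1$. Given $w\in S(t',u)$, take a $\pre$-minimal $w'\in S(t,w)$ with $t(w')=j$. At the nodes from $w$ up to but excluding $w'$, we have $t>j$ and so $t'=t$. Therefore $w'\in S(t',u)$, and a step of size $t'(w')=j+1$ is available at $w'$. Hence comeager many $x\in[t',u]$ have $\liminf_ix_i=j+1$. One of $j$ and $j+1$ is even and the other is odd.
\end{proof}

\begin{lemma}\label{widening}
No continuously Baire set $X$ alternates on a widening tree $S$.
\end{lemma}
\begin{proof}
Call the sets $[n,u]$ with $u\in S$ and $n\le|u|+1$ \textbf{boxes}. They are closed, and they are nonempty because $S$ is widening. If $x\in[n,u]\cap[n',u']$ and $u\pre u'$, then
\[x\in[\max(n,n'),u']\subseteq[n,u]\cap[n',u'].\]
So the boxes form a base of a topology $\tau$ on $[S]$. It refines the usual topology and is Polish by Fact~\ref{polish}. Hence $X\cap[S]$ has the Baire property in $\tau$. Choose a $\tau$-open set $U$ and $\tau$-dense $\tau$-open sets $O_0\supseteq O_1\supseteq\cdots$ such that $X$ agrees with $U$ on $\bigcap_kO_k$. A box is \textbf{$k$-good} if it is included in $O_k$ and is either included in $U$ or disjoint from $U$. Every box includes a $k$-good box.

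We construct integers $0=\ell_0<\ell_1<\cdots$ and $0=n_0\le n_1\le\cdots$ with $n_k\le\ell_k$ and the following property.
\begin{equation}\label{star}
\text{If }|v|=\ell_k\text{, there is }w\in S(n_k+1,v)\text{ with }|w|=\ell_{k+1}\text{ such that }[n_{k+1},w]\text{ is }k\text{-good.}
\end{equation}
Given $\ell_k$ and $n_k$, choose for each of the finitely many $v$ of depth $\ell_k$ a $k$-good box $[m_v,w_v]\subseteq[n_k+1,v]$ and a point $x^v$ in it. Let $n_{k+1}\ge n_k$ be at least as large as all $m_v$. Let $\ell_{k+1}>\ell_k$ be at least as large as $n_{k+1}$ and all $|w_v|$. Then $w=x^v|\ell_{k+1}$ satisfies \eqref{star}, since $[n_{k+1},w]\subseteq[m_v,w_v]$.

Put $t(v)=n_k$ for $\ell_k\le|v|<\ell_{k+1}$. Then $t(v)+1\le|v|+1<d(v)$. We show that $t$ violates alternation. Let $u\in S$ and $t\le t'\le t+1$.

Every node of $S(t',u)$ has, for all large $k$, an extension $v\in S(t',u)$ of depth $\ell_k$. Take $w$ as in \eqref{star}. The steps from $v$ to $w$ have size at least $n_k+1\ge t'$, so $w\in S(t',u)$. Moreover,
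\begin{equation}\label{incl}
[t',w]\subseteq[t,w]\subseteq[n_{k+1},w]\subseteq O_k.
\end{equation}
As the $O_k$ decrease, each of them includes a dense open subset of $[t',u]$ in the usual topology. So $X$ agrees with $U$ on a comeager subset of $[t',u]$. The case $t'=t$ gives the same conclusion for $[t,u]$.

Now fix one $w$ as in \eqref{incl}. Since $[t,w]$ is included in $U$ or disjoint from $U$, the set $X$ is either comeager in both $[t,w]$ and $[t',w]$ or meager in both. These are nonempty open subsets of $[t,u]$ and $[t',u]$, respectively. By Baire's theorem, $X$ cannot be comeager in one of $[t,u]$ and $[t',u]$ and meager in the other.
\end{proof}

These two lemmas already give the last assertion of Theorem~\ref{borel}.

\begin{proposition}
Some sentence is true for the Borel sets and false for the Boolean combinations of $F_\sigma$ sets.
\end{proposition}
\begin{proof}
For a set $S$ of nodes and a node $e$, let $S^e=\{v\in S\mid e\pre v\}$. The sentence says the following for every $S$ and every antichain $E$ of nodes. If for each $e\in E$ the set $S^e$ is a tree on which some set alternates, then a single set alternates on all these trees. This holds for the Borel sets, which are closed under countable unions.

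Suppose that it holds for the Boolean combinations of $F_\sigma$ sets. There are countably many trees that are regular languages. Each of them is bounded, because it has finitely many left quotients. Place a copy of the $n$th such tree above the node $1^n0$. By Lemma~\ref{bounded} and the sentence, there is one $m$ such that on every regular tree, a Boolean combination of $m$ sets of class $G_\delta$ alternates. For fixed $m$, this property of a tree is definable in S2S. By Fact~\ref{rabin}(b), every tree has it. This contradicts Lemma~\ref{widening}.
\end{proof}

\subsection{Classes without regularity}
Under hypothesis (b) of Theorem~\ref{main} we use a different formula.

\begin{definition}
A threshold $t$ on $S$ is \textbf{rare} for $X$ if every $x\in X\cap[S]$ satisfies $x_i=t(x|i)$ for only finitely many $i$. The set $X$ \textbf{stretches} $S$ if some threshold is rare, and for every rare $t$ and every $u\in S$ there are $v\in S(t,u)$ and a rare $t'$ such that $t'>t$ on $S(t',v)$.
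\end{definition}

This is again a definable property of $X$ and $S$.

\begin{lemma}\label{stretch}
No set stretches a bounded tree. Every widening tree is stretched by a $\mathbf\Pi^0_3$ set.
\end{lemma}
\begin{proof}
If $X$ stretches $S$, choose rare thresholds $t_k$ and nodes $u_k$ such that $u_{k+1}\in S(t_k,u_k)$ and $t_{k+1}>t_k$ on $S(t_{k+1},u_{k+1})$. Then $S(t_{k+1},u_{k+1})\subseteq S(t_k,u_k)$. By induction, $t_k\ge k$ on $S(t_k,u_k)$. So $d(u_k)>k$, and $S$ is not bounded.

Let $S$ be widening and $X=\{x\in[S]\mid x_i\to\infty\}$. For every $n$, the threshold $\min(n,d-1)$ is rare. Given a rare $t$ and $u\in S$, it therefore suffices to find $v\in S(t,u)$ and $n\le|v|$ with $t<n$ on $S(n,v)$. Suppose that there are none. We construct $v_n\in S(t,u)$ with $|v_n|\ge n$, starting from $v_0=u$. Take a $\pre$-minimal $w\in S(n,v_n)$ with $t(w)\ge n$, and let $v_{n+1}$ be child number $t(w)$ of $w$. By minimality, $v_{n+1}\in S(t,u)$. All steps from $v_n$ to $v_{n+1}$ have size at least $n$. The branch through all $v_n$ thus lies in $X$ and shows that $t$ is not rare, a contradiction.
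\end{proof}

From now until the end of Section~\ref{secarith}, let $\Gamma$ be as in Theorem~\ref{main}. In case (a), let $\nu(S)$ say that some set alternates on $S$. In case (b), let $\nu(S)$ say that no set stretches $S$. In both cases, \emph{$\nu$ is true of bounded trees and false of widening trees}. This is all that we use about $\Gamma$.

\subsection{Local boundedness}
Let $T=(\N\times\N)^{<\omega}$. We regard $T$ as a regular set of nodes by writing the letter $(i,j)$ as $1^i01^j0$. The \textbf{successors} of $v\in T$ are the nodes $v(i,j)$. In S2S, we can define the successors of $v$, compare their first coordinates, and compare the second coordinates of those with equal first coordinates.

Let $T_u=\{v\in T\mid u\pre v\}$. A set $A\subseteq T$ is \textbf{dense above} $u$ if it meets $T_w$ for every $w\in T_u$, and \textbf{nowhere dense} if it is dense above no node. The nowhere dense sets form an ideal. A statement holds \textbf{almost everywhere} if it holds outside a nowhere dense set. A function $f\colon T\to\N$ is \textbf{locally bounded on} $A$ if every node of $T$ has an extension $u\in T$ such that $f$ is bounded on $A\cap T_u$. We omit $A$ when $A=T$, and we define \textbf{locally constant} in the same way. Changing $f$ on a nowhere dense set does not affect these properties.

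For $F\subseteq T$ and $v\in T$, let $F_v$ be the set of successors of $v$ that lie in $F$.

\begin{proposition}\label{lb}
There is a formula which, for $F\subseteq T$ with all $F_v$ finite, expresses that $v\mapsto\#F_v$ is locally bounded.
\end{proposition}
\begin{proof}
An \textbf{$F$-tree} is a tree $S\subseteq T$ in which the children of each $v\in S$ extend pairwise distinct elements of $F_v$. The formula says that every node of $T$ has an extension $u\in T$ such that all $F$-trees included in $T_u$ satisfy $\nu$.

If $\#F_v$ is bounded on $T_u$, then all $F$-trees in $T_u$ are bounded. So local boundedness implies the formula. If local boundedness fails, there is $u_0$ such that $\#F_v$ is unbounded on $T_u$ for all $u\in T_{u_0}$. Each such $T_u$ includes a widening $F$-tree, which refutes the formula. To construct it, start with a root $v\in T_u$ with $\#F_v\ge2$. Given a node $v$ of depth $n$, choose as its children one extension $w$ with $\#F_w\ge n+3$ of each element of $F_v$.
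\end{proof}

\section{Interpreting arithmetic}\label{secarith}
A \textbf{family} is a sequence $Y=(Y(v))_{v\in T}$ of subsets of $\N$, coded by $\{v(i,0)\mid i\in Y(v)\}$. A function $a\colon T\to\N$ is coded as a family of singletons. It is a \textbf{selector} for $Y$ if $a(v)\in Y(v)$ for all $v$. Pointwise membership and pointwise comparison of functions are definable, and so is the family $[a,b]$ of intervals $\{a(v),\dots,b(v)\}$.

A \textbf{weighting} is a function $W\colon T\times\N\to\N$ such that each $W(v,\cdot)$ has finite support. It is coded by $\{v(i,j)\mid j<W(v,i)\}$. We write $W_a(v)=W(v,a(v))$. Applying Proposition~\ref{lb} to $\{v(a(v),j)\mid v\in A,\ j<W_a(v)\}$, we can express that $W_a$ is locally bounded on $A$.

A \textbf{shift} is a map $s\colon T\to T$ that is either the identity or sends each node to one of its successors. Shifts are injective and are coded by their images. Since $s(A)\cap T_u$ and $s(A\cap T_u)$ differ at most in $u$, a function $f$ is locally bounded on $s(A)$ if and only if $f\circ s$ is locally bounded on $A$.

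\subsection{Comparing cardinalities}
The following lemma is a category version of \cite[Lemma 2.1]{BPT16}.

\begin{lemma}\label{mix}
Let $Y,Z$ be families of finite nonempty sets such that $\#Y$ is locally bounded, and let $s$ be a shift. The following are equivalent.
\begin{tfae}
\item $\#Y(v)\le\#Z(s(v))$ almost everywhere.
\item For every weighting $W$ there is a weighting $W'$ such that for every selector $a$ for $Y$ there is a selector $b$ for $Z$ with the following property: for all $A\subseteq T$, the function $W_a$ is locally bounded on $A$ if and only if $W'_b$ is locally bounded on $s(A)$.
\end{tfae}
In particular, (i) is definable for such $Y,Z,s$.
\end{lemma}
\begin{proof}
Assume (i). Wherever the inequality holds, choose an injection $h_v\colon Y(v)\to Z(s(v))$. Given $W$, put $W'(s(v),h_v(i))=W(v,i)$ for these $v$ and $i\in Y(v)$, and let $W'$ vanish elsewhere. Given $a$, choose $b$ with $b(s(v))=h_v(a(v))$ for these $v$. Then $W_a=W'_b\circ s$ almost everywhere, which gives (ii).

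Assume that (ii) holds and (i) fails. As $\#Y$ is locally bounded and the nowhere dense sets form an ideal, there are $n\in\N$, $u\in T$ and a set $B$ dense above $u$ such that
\[\#Y(v)=n>\#Z(s(v))\qquad\text{for all }v\in B.\]
Since $B\cap T_w$ is infinite for all $w\in T_u$, we can choose $f=(f_1,\dots,f_n)\colon B\to\N^n$ such that every fiber of $f$ is dense above $u$. Let $a_1,\dots,a_n$ be selectors that enumerate $Y(v)$ for each $v\in B$. Let $W$ be a weighting with $W_{a_i}=f_i$ on $B$ for all $i$. Take $W'$ and $b_1,\dots,b_n$ as in (ii). For $i<j$ and $c\in\N$, put
\[A_{ij}(c)=\{v\in B\mid b_i(s(v))=b_j(s(v))\text{ and }f_i(v)=c\}.\]
The function $f_i$ is bounded on $A_{ij}(c)$, and $W'_{b_i}=W'_{b_j}$ on $s(A_{ij}(c))$. Applying (ii) first to $a_i$ and then to $a_j$, we see that $f_j$ is locally bounded on $A_{ij}(c)$.

We now choose numbers $c_1,\dots,c_n$ and nodes $u=u_1\pre\dots\pre u_n$, beginning with $c_1=0$. For $j>1$, choose $u_j$ such that $f_j$ is bounded on $T_{u_j}\cap\bigcup_{i<j}A_{ij}(c_i)$, and let $c_j$ exceed the bound. There is $v\in B\cap T_{u_n}$ with $f(v)=(c_1,\dots,c_n)$. As $\#Z(s(v))<n$, we have $b_i(s(v))=b_j(s(v))$ for some $i<j$. Then $v\in T_{u_j}\cap A_{ij}(c_i)$ and $f_j(v)=c_j$, contrary to the choice of $c_j$.
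\end{proof}

\subsection{Names}
A \textbf{number name} is a locally constant function $a\colon T\to\N$. A \textbf{set name} is a family $Y$ such that, for every number name $a$, the indicator function of $\{v\mid a(v)\in Y(v)\}$ is locally constant.

\begin{lemma}\label{names}
The classes of number names and of set names are definable. So is the relation between $u\in T$ and number names $a,b,c$ which says that $a+b=c$ almost everywhere on $T_u$.
\end{lemma}
\begin{proof}
Proposition~\ref{lb}, applied to the code of $[0,a]$, expresses that $a$ is locally bounded. For such $a$, Lemma~\ref{mix} with $Y=Z=[0,a]$ expresses that $a\le a\circ s$ almost everywhere. We claim that a locally bounded $a$ is locally constant if and only if this holds for every shift $s$.

Necessity is clear. For sufficiency, let $s(v)$ be a successor of $v$ at which $a$ is minimal. Every node has an extension $u$ such that $a$ is bounded and $a\le a\circ s$ on $T_u$. Then $a$ is nondecreasing on $T_u$ with respect to $\pre$. So it is constant above any node of $T_u$ at which it attains its maximum. Thus number names are definable, and hence so are set names.

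For addition, redefine $a,b,c$ to be $0$ outside $T_u$. Then $a+b=c$ almost everywhere if and only if, almost everywhere, $a\le c$ and $\#[0,b]=\#[\min(a,c),c]$. The last condition is expressed by two applications of Lemma~\ref{mix} with the identity shift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $T$, with longer nodes as stronger conditions, as Cohen forcing. For a generic filter $G$, a number name $a$ denotes its eventual value along $G$. A set name $Y$ denotes the set of those $n$ that lie in $Y(v)$ for all sufficiently long $v\in G$. Every natural number is denoted by a constant function. Every subset of $\N$ in the extension is denoted by a set name, since a forcing name $\dot r$ can be replaced by $Y(v)=\{n\mid v\Vdash n\in\dot r\}$.

For formulas of second-order arithmetic with such names as parameters, the forcing relation therefore obeys the following recursion.
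\begin{itemize}
\item $u\Vdash a+b=c$ if and only if $a+b=c$ almost everywhere on $T_u$.
\item $u\Vdash a\in Y$ if and only if $a(v)\in Y(v)$ almost everywhere on $T_u$.
\item $u\Vdash\phi\land\psi$ if and only if $u\Vdash\phi$ and $u\Vdash\psi$.
\item $u\Vdash\lnot\phi$ if and only if no $v\in T_u$ forces $\phi$.
\item $u$ forces a universal statement about numbers, or about sets, if and only if it forces every instance given by a number name, or by a set name.
\end{itemize}
By Lemma~\ref{names}, these clauses effectively translate each $\phi$ into a monadic formula defining $u\Vdash\phi$. Let $\phi^*$ say that the root forces $\phi$. A sentence of first-order arithmetic is forced if and only if it is true, which gives the last assertion.
\end{proof}

\section{The real line}\label{secline}
\subsection{The covering property}
Fix sets $A_0,A_1,\ldots\subseteq\R$. A set $K\subseteq\R$ is \textbf{$k$-split} for $(A_i)$ if there are relatively $F_\sigma$ sets $\emptyset=F_0\subseteq\dots\subseteq F_k=K$ with $A_i\cap F_{i+1}\subseteq F_i$ for all $i<k$. This property is preserved when $K$ or the $A_i$ shrink. If $k>0$ and $K$ includes all $A_i$, then $K$ is $k$-split if and only if $\R$ is.

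Let $X\subseteq\R$, $P\colon X\to\{0,\dots,m-1\}$ and $k>0$. Put $A_i=\{x\in X\mid P(x)\equiv i\bmod m\}$. In the \textbf{separation game} of $(P,k)$, Pathfinder writes the decimal expansion of a real $x$ symbol by symbol. Separator answers each symbol with a number below $k$, producing a sequence $y$. Pathfinder wins if $x\in A_{\limsup y}$.

\begin{fact}[{\cite[Sections 1.4 and 6.2]{Man24}}]\label{manthe}
\begin{parts}
\item Separator has a winning strategy if and only if $X$ is $k$-split for $(A_i)$.
\item The proof of \cite[Theorem 1.2]{Man24} needs only two consequences of determinacy: the members of $\mc C$ have the restricted Baire property, and the separation games of maps with fibers in $\mc C$ are determined.
\end{parts}
\end{fact}

If $A$ has the covering property and $K$ is closed, then $A\cap K$ has it too. To see this, add the closed sets disjoint from $K$ to a given family.

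\begin{lemma}\label{reflect}
Suppose that all $A_i$ have the covering property. If a closed set $K$ is not $k$-split for $(A_i)$, then there are Borel sets $A_i'\subseteq A_i$ such that $K$ is not $k$-split for $(A_i')$.
\end{lemma}
\begin{proof}
We first note, for arbitrary $A_i$, that $K$ is $(k+1)$-split if and only if the closed $k$-split sets $\sigma$-cover $A_k\cap K$. For necessity, write $F_k$ as a countable union of closed sets. For sufficiency, let the closed sets $K_n\subseteq K$ cover $A_k\cap K$ and be $k$-split by sets $F_i^n$. Put $F_i=\bigcup_n(F_i^n\setminus\bigcup_{j<n}K_j)$ for $i\le k$, and $F_{k+1}=K$.

We use induction on $k$, the case $k=0$ being trivial. If $K$ is not $(k+1)$-split, the covering property yields a $G_\delta$ set $M\subseteq A_k\cap K$ that is not $\sigma$-covered by the closed $k$-split sets. After removing from $M$ all relatively open subsets that are so covered, $M$ is still a nonempty $G_\delta$ set, and $\overline{M\cap I}$ is not $k$-split for any open rational interval $I$ that meets $M$. By induction, this is witnessed by Borel sets $A_i^I\subseteq A_i$. Put $A_i'=\bigcup_IA_i^I$ for $i<k$, and $A_k'=M$.

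If $K$ were $(k+1)$-split for $(A_i')$, then $M$ would be $\sigma$-covered by closed sets that are $k$-split for $(A_i')$. By Baire's theorem, one of them would include some nonempty $\overline{M\cap I}$. This contradicts the choice of the $A_i^I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
We check the two conditions of Fact~\ref{manthe}(b). Let $A\in\mc C$ and let $K$ be closed. Let $U$ be the largest relatively open subset of $K$ in which $A$ is comeager. For every $G_\delta$ set $M\subseteq A\cap K$, the set $M\setminus U$ is meager in $K$, as otherwise it would be comeager in a nonempty relatively open set. So $M$ is $\sigma$-covered by the closed subsets of $K$ that are nowhere dense in $K$ or included in $U$. Hence so is $A\cap K$, and $A\cap K$ differs from $U$ by a meager subset of $K$.

Next, let $P$ have fibers in $\mc C$, and suppose that Separator has no winning strategy in the game of $(P,k)$. Then $\R$ is not $k$-split for $(A_i)$. Take $A_i'$ as in Lemma~\ref{reflect} and let $X'=\bigcup_{i<k}A_i'$. As $P$ is constant on each $A_i'$, the map $P|_{X'}$ is Borel. By Fact~\ref{manthe}(a), Separator has no winning strategy in the game of $(P|_{X'},k)$. So Pathfinder has one, by Borel determinacy \cite{Mar75}. The same strategy wins the game of $(P,k)$.
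\end{proof}

\begin{proof}[Proof of Corollary~\ref{solovay}]
It suffices to show that every set of reals has the covering property in $L(\R)^{L[G]}$, since this model of ZF+DC has the same projective sets as $L[G]$. The argument is a standard one; compare \cite{DT98}. Work in $L[G]$, and let $A$ and $\mc I$ be definable from ordinals and a real $r$. We may assume that closed subsets of members of $\mc I$ belong to $\mc I$. Let $F$ be the union of the countably many members of $\mc I$ coded in $L[r]$, and suppose that $A\nsubseteq F$.

By Solovay's analysis \cite{Sol70}, $L[r]$ contains a poset, countable in $L[G]$, and a name $\dot x$ such that $\dot x^H\in A\setminus F$ for every filter $H$ generic over $L[r]$. These filters form a Polish space with basic open sets $N_q=\{H\mid q\in H\}$, on which $f(H)=\dot x^H$ is continuous. Each $\overline{f(N_q)}$ is coded in $L[r]$, by definability of forcing. It is not included in $F$, so it is not in $\mc I$. By Baire's theorem, $\mc I$ does not $\sigma$-cover the range of $f$. This range is an analytic subset of $A$, and Fact~\ref{solecki} applies.
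\end{proof}

\subsection{A counterexample}
For disjoint $A,B\subseteq\R$, let $H(A,B)$ say that there is a Cantor set $C\subseteq A\cup B$ such that $C\cap B$ is dense in $C$ and includes no Cantor set. This is a monadic formula, and its meaning is the same for all the algebras in Theorem~\ref{counter}. Consider the following sentence.
\begin{equation}\label{sep}
\text{If }A\cap B=\emptyset\text{ and }\lnot H(A,B)\text{, then there is }F\text{ with }A\subseteq F\subseteq\R\setminus B\text{ and }\lnot H(F,\R\setminus F).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{counter}]
For Borel $A,B$ with $\lnot H(A,B)$, Fact~\ref{klw} gives an $F_\sigma$ set $F$ with $A\subseteq F\subseteq\R\setminus B$. A dense $G_\delta$ subset of a Cantor set includes a Cantor set, so $H(F,\R\setminus F)$ fails. Thus \eqref{sep} is true for the Borel sets.

For the counterexample, identify $(2^\omega)^3$ with a Cantor set in $\R$. Let $D\subseteq2^\omega$ consist of the sequences with finitely many ones. By Fact~\ref{grz}, there are a universally meager set $P$ and a map $g\colon P\to2^\omega\setminus D$ with nonmeager range. For $p,\zeta\in2^\omega$, let $p*\zeta$ result from $\zeta$ by replacing its $n$th one by $p(n)$, for every $n$. Define
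\[C_p=\{(\zeta,p*\zeta,g(p))\mid\zeta\in2^\omega\},\qquad M=(2^\omega\setminus D)\times2^\omega\times2^\omega,\qquad A=M\cap\bigcup_{p\in P}C_p,\qquad B=D^3.\]
Each $C_p$ is a Cantor set disjoint from $B$. Let $\pi\colon M\to2^\omega$ read off the second coordinate at the positions where the first coordinate has a one. Then $\pi$ is continuous and equals $p$ on $C_p\cap M$.

Let $K$ be closed. In the Polish space $K\cap M$, let $U$ be the union of the open sets on which $\pi$ is constant. Then $\pi(U)$ is countable. As $P$ is universally meager, $\pi^{-1}(P)$ is meager in the exterior of $U$, and the boundary of $U$ is nowhere dense. So $A\cap K$ is the union of a meager subset of $K$ and countably many sets $C_p\cap M\cap K$. In particular, $A$ has the restricted Baire property. If a Cantor set $K$ is included in $A\cup B$, then $A$ is comeager in $K$, so some $C_p$ has nonempty interior in $K$. Then $B$ is not dense in $K$. This shows $\lnot H(A,B)$.

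Now let $F$ have the restricted Baire property, with $A\subseteq F\subseteq\R\setminus B$. We show $H(F,\R\setminus F)$. Suppose first that $F$ is nonmeager in $\{\zeta\}\times\{\eta\}\times2^\omega$ for some $\zeta,\eta\in D$. Then $F$ includes a dense $G_\delta$ subset $F_0$ of a nonempty clopen part of this set. As $B$ is dense there, every $F_\sigma$ superset of $F_0$ meets $B$. The Cantor set given by Fact~\ref{klw} for $F_0$ and $B$ witnesses $H(F,\R\setminus F)$.

Otherwise, $F$ is meager in each of these countably many sets. Since $g$ has nonmeager range, there is $p\in P$ with $(\zeta,\eta,g(p))\notin F$ for all $\zeta,\eta\in D$. If $\zeta\in D$, then $p*\zeta\in D$. So $C_p\setminus F$ equals $C_p\setminus M$, which is countable and dense in $C_p$. Thus $C_p$ witnesses $H(F,\R\setminus F)$, and \eqref{sep} fails.

Finally, assume $V=L$. There is a coanalytic set $Q\subseteq2^\omega$ without a perfect subset such that every real is Turing reducible to a member of $Q$ \cite{Kec75}. Take
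\[P=\{z\oplus q\mid q\in Q,\ z\le_Tq,\ z\notin D\},\qquad g(z\oplus q)=z.\]
Then $P$ is coanalytic and has no uncountable analytic subset. It is universally meager: a nonmeager preimage under a nowhere constant continuous map would include a nonmeager $G_\delta$ set, whose image would be an uncountable analytic subset of $P$. With this choice, $A$ is coanalytic. All $\sigma$-combinations of analytic sets have the restricted Baire property, so the same $A$ and $B$ refute \eqref{sep} for both remaining algebras.
\end{proof}

\end{document}
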